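\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\k}{\Bbbk}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\oX}{\overline{X}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wN}{\widetilde{N}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\wK}{\widetilde{K}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\hS}{\widehat{S}}
\DeclareMathOperator{\Hom}{Hom}
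\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Vanishing cycles and local coefficients]{Vanishing cycles of
logarithmic forms and homology with local coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold or a smooth quasi-projective
variety. Every class in $H^1(X,\R)$ is the real part of a logarithmic
$1$-form. We show that the equivariant chain complex of the universal
cover, completed in the direction of such a class, splits into pieces
supported near the zeros of the form. Two structure theorems follow.
In every degree, the homological Bieri--Neumann--Strebel--Renz
invariant of $X$ is the complement of finitely many rational linear
subspaces; in degree one, this is due to Delzant and Rogov. Over an
algebraically closed field of any characteristic, all homology jump
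loci of $X$ are finite unions of torsion-translated subtori; in
characteristic zero, this is the theorem of Green--Lazarsfeld, Simpson,
Arapura, and Budur--Wang.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Twisted homology of varieties}
The homology of a finite complex $X$ with coefficients in a module over
$\pi=\pi_1(X)$ is computed by the equivariant chain complex
$C_\bullet(\wX)$ of the universal cover. In \cite{PS1}, Papadima and
Suciu filtered this complex by the powers of the augmentation ideal.
They obtained information on infinite cyclic covers, and upper bounds
for twisted Betti numbers in terms of the mod $p$ cohomology ring.
Their motivation came from hyperplane arrangements and from cohomology
jump loci. In \cite{PS2}, they went on to use jump loci to bound the
invariants that govern the finiteness properties of abelian covers.

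For an arbitrary complex, little more can be said, since any matrix
over $\Z\pi$ occurs in the boundary maps of some complex with
fundamental group $\pi$. Smooth varieties are far more rigid, and this
rigidity is well understood in two cases. With finite-dimensional
complex coefficients, Hodge theory applies in all degrees. In degree
one, where only $\pi$ matters, the relevant jumps come from maps onto
curves. Here we treat all degrees, with coefficients that may be
modular, or of infinite rank.

Throughout, $X$ is a \emph{quasi-K\"ahler manifold}:
$X=\oX\setminus D$, where $\oX$ is a connected compact K\"ahler
manifold and $D$ is a divisor with simple normal crossings, possibly
empty. This includes all connected smooth quasi-projective varieties,
and in particular all arrangement complements.

\subsection{A localization formula}
Let $\chi\in H^1(X,\R)=\Hom(\pi,\R)$ be non-zero. There is a unique
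logarithmic $1$-form $\omega_\chi$ with purely imaginary residues whose
real part represents $\chi$. Let $Z$ be a connected component of its
zero locus in $\oX$. Near $Z$, we have $\omega_\chi=df$ with $f|_Z=0$.
The function $f$ has a Milnor tube $N$ and a Milnor fiber $M$, both
taken inside $X$. For a right $\Z\pi$-module $L$, the \emph{vanishing
homology} along $Z$ is
\[
V_i(\omega_\chi,Z;L)=H_i(N,M;L).
\]
Precise definitions are in \S\ref{sect:vanishing}. Write
$\widehat{\Z\pi}_\chi$ for the Novikov completion of $\Z\pi$ in the
direction of $\chi$.

\begin{thm}
\label{thm:A}
For every right $\widehat{\Z\pi}_\chi$-module $L$ and every $i\ge0$,
\[
H_i(X;L)\cong\bigoplus_Z V_i(\omega_\chi,Z;L),
\]
where $Z$ runs through the connected components of the zero locus of
$\omega_\chi$.
\end{thm}

Theorem \ref{thm:local} gives a chain-level version. No assumption is
made on the singularities of the zero locus, or on the rationality of
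$\chi$. Real Morse--Novikov theory would only bound the left side by
the right side; the point is that nothing cancels.

The reason for this is not new. A flow along which $\omega_\chi$ has
constant argument has no orbit joining two zeros, unless that argument
is the argument of a period. We take this device from Kontsevich and
Soibelman \cite{KS}, who compare local and global Betti cohomology of
holomorphic $1$-forms, with rank one coefficients. A related
decomposition underlies Simpson's Lefschetz theorem for leaves
\cite{Si2}. We carry the argument out over the non-commutative Novikov
ring, and combine it with a deformation argument in the space of
forms. This leads to our two main results.

\subsection{The Bieri--Neumann--Strebel--Renz invariants}
For a commutative ring $R$ and an integer $q\ge0$, put
\[
\Sigma^q(X;R)=\{\chi\in H^1(X,\R)\setminus\{0\}\mid
H_i(X;\widehat{R\pi}_\chi)=0\text{ for all }i\le q\}.
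\]
These are the homological BNSR invariants of $X$, in the form given by
Farber, Geoghegan, and Sch\"utz \cite{FGS}. For aspherical $X$, they
are the invariants of $\pi$ defined in \cite{BNS,BR}; see \cite{Bi}.
Some authors replace $\chi$ by $-\chi$, which will make no difference.
For a general complex, these open cones need be neither symmetric nor
complements of linear subspaces.

\begin{thm}
\label{thm:B}
There is a finite set $\EE$ of rational linear subspaces of
$H^1(X,\R)$, each a mixed Hodge substructure, with the following
property. For every $R$ and $q$, there are $E_1,\dots,E_m\in\EE$ such
that
\[
\Sigma^q(X;R)=H^1(X,\R)\setminus(\{0\}\cup E_1\cup\dots\cup E_m).
\]
In particular, $\Sigma^q(X;R)=-\Sigma^q(X;R)$, and this set is either
empty or dense.
\end{thm}

The proof is given in \S\ref{sect:sigma}, along with a local criterion
for membership in $\Sigma^q(X;R)$. When $X$ is compact, each $E_j$ is
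pulled back along a holomorphic map to a complex torus. When $X$ is
quasi-projective, it is pulled back along a morphism to a semi-abelian
variety.

For $q=1$ and $R=\Z$, Theorem \ref{thm:B} follows from Delzant's
theorem \cite{De2} in the compact case, and from its extension by Rogov
\cite{Ro} in the quasi-projective case. In higher degrees, the general
results we know of are inclusions. Jump loci and their tropicalizations
give upper bounds \cite{PS2,Su1,Su2}. Forms with isolated zeros give
lower bounds, as in the work of Kohno and Pajitnov \cite{KP} and of
Llosa Isenrich and Py \cite{LP}. Theorem \ref{thm:B} determines the
shape of the invariants themselves. For aspherical $X$, it reduces the
property $\mathrm{FP}_q$ for subgroups containing $[\pi,\pi]$ to
finitely many linear conditions (Corollary \ref{cor:FP}).

\subsection{Jump loci in arbitrary characteristic}
Let $\k$ be an algebraically closed field, and let $L$ be a
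finite-dimensional right $\k\pi$-module. The jump loci
\[
\VV^q_s(X,L)=\{\rho\in\Hom(\pi,\k^\times)\mid
\dim_\k H_q(X;L\otimes\rho)\ge s\}
\]
are Zariski closed. A rational subspace $E\subset H^1(X,\R)$ determines
a subtorus $\TT_E$ of the character group, of dimension $\dim E$.

\begin{thm}
\label{thm:C}
For all $\k$, $L$, $q\ge0$ and $s\ge1$, every positive-dimensional
irreducible component of $\VV^q_s(X,L)$ is a translate of a subtorus
$\TT_E$, where $E$ is an intersection of members of $\EE$. If $\k$ has
positive characteristic, then $\VV^q_s(X,\k)$ is a finite union of
torsion-translated subtori.
\end{thm}

We prove this in \S\ref{sect:jump}. For $L=\k=\C$, linearity and
torsion are due to Green--Lazarsfeld \cite{GL}, Simpson \cite{Si1},
Arapura \cite{Ar}, Wang \cite{Wa}, and Budur--Wang \cite{BW1,BW2}.
Schnell \cite{Sc} proved linearity for complexes of complex
constructible sheaves on abelian varieties. In positive characteristic,
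the case $q=1$ for compact $X$ is due to Delzant \cite{De1}. For
algebraic varieties, Galois actions give an arithmetic approach to
statements of this kind; see \cite{EK}. Our proof needs no arithmetic
and no semisimplicity, and one finite list of subtori serves for all
coefficients. The use of valuations follows \cite{BG,De1,PS2}.

As a consequence, the mod $p$ Betti numbers of the congruence covers of
level prime to $p$ are polynomial periodic (Corollary
\ref{cor:periodic}).

\subsection{Scope}
We do not treat the homotopical BNSR invariants, nor the higher
invariants of the group $\pi$ when $X$ is not aspherical. In
characteristic zero, we recover linearity of the jump loci, but not
the torsion property of the translations.

\section{Novikov homology}
\label{sect:novikov}

This section collects the formal properties of completed chain
complexes that we need. Fix a group $\pi$ and a non-zero homomorphism
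$\chi\colon\pi\to\R$.

\subsection{Novikov rings}
The ring $\widehat{R\pi}_\chi$ consists of the formal sums
$\sum n_g g$, $n_g\in R$, such that for every $b\in\R$ only finitely
many $g$ satisfy $n_g\ne0$ and $\chi(g)\le b$. We write
$\Lambda=\Z\pi$ and $\hL=\widehat{\Z\pi}_\chi$. Chain complexes of
covers are left modules, and coefficients are right modules.

\begin{lemma}
\label{lem:open}
Let $X$ have the homotopy type of a connected finite complex. Then
$\Sigma^q(X;R)$ is open.
\end{lemma}

\begin{proof}
This is well known \cite{BR,FGS}; here is the argument. Let
$\chi\in\Sigma^q(X;R)$. The completed cellular complex is free, so
there are maps $s$ with $\partial s+s\partial=\id$ in degrees at most
$q$. Truncate their entries to get maps $s'$ over $R\pi$ such that, in
those degrees, $u=\partial s'+s'\partial$ differs from $\id$ by a
matrix supported in $\{\chi>0\}$. This support condition persists for
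$\chi'$ near $\chi$. Hence $u$ is invertible over
$\widehat{R\pi}_{\chi'}$ in degrees at most $q$. Being null-homotopic,
it forces the homology to vanish in those degrees.
\end{proof}

\begin{lemma}
\label{lem:induced}
Let $(K,K')$ be a finite CW-pair with a regular $\pi$-cover, possibly
disconnected. Suppose that $\chi$ vanishes on the monodromy of every
loop in $K$. Then $H_i(K,K';\widehat{R\pi}_\chi)=0$ if and only if
$H_i(K,K';R\pi)=0$.
\end{lemma}

\begin{proof}
Put $G=\ker\chi$. The equivariant chain complex of the pair is
$\Lambda\otimes_{\Z G}C$, with $C$ a finite free $\Z G$-complex. As a
right $RG$-module, $R\pi$ is a direct sum of copies of $RG$, indexed by
$\chi(\pi)$. The completion is the restricted product of the same
copies, consisting of the families whose support is finite below every
bound. Both operations are exact, and commute with tensoring by $C$.
So the two groups are the direct sum and the restricted product of
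copies of $H_i(RG\otimes_{\Z G}C)$.
\end{proof}

\subsection{Completed singular chains}
A \emph{filtered space} is a $\pi$-space $Y$ with a decreasing family
of subspaces $Y_a$, $a\in\R$, such that $gY_a=Y_{a+\chi(g)}$ and every
compact set lies in some $Y_a$. Let $S(Y)$ be the singular chain
complex. For an invariant subspace $Y'$, put
\[
\hS(Y)=\varprojlim_{b\to\infty}S(Y)/S(Y_b),\qquad
\hS(Y,Y')=\varprojlim_{b\to\infty}S(Y)/(S(Y')+S(Y_b)).
\]
These are complexes of left $\hL$-modules. They do not change if the
filtration is replaced by one at bounded distance from it. The towers
involved are surjective, so a compatible family of quasi-isomorphisms
at all levels $b$ induces a quasi-isomorphism of the limits.

\begin{lemma}
\label{lem:window}
Let $u\colon Y\to Y'$ be an equivariant map with $u(Y_a)\subset Y'_a$.
Suppose there is $\kappa>0$ such that
$H_*(Y_a,Y_b)\to H_*(Y'_a,Y'_b)$ is an isomorphism whenever
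$0<b-a\le\kappa$. Then $\hS(Y)\to\hS(Y')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The five lemma gives an isomorphism for all $a<b$. Let
$a\to-\infty$, and then pass to the inverse limit over $b$.
\end{proof}

\begin{lemma}
\label{lem:cellular}
Let $(K,K')$ be a finite simplicial pair with a regular $\pi$-cover
$(\wK,\wK')$. Let $h\colon\wK\to\R$ be continuous, with
$h(gx)=h(x)+\chi(g)$, and filter $\wK$ by the sets $\{h>a\}$. Then
$\hS(\wK,\wK')$ is quasi-isomorphic over $\hL$ to
$\hL\otimes_\Lambda C_\bullet(\wK,\wK')$.
\end{lemma}

\begin{proof}
The oscillation of $h$ on simplices is bounded. So we may replace
$\{h>a\}$ by the largest subcomplex it contains. Ordering the vertices
of $K$ gives an equivariant map from simplicial to singular chains,
which is a quasi-isomorphism at every level. The limit of the
simplicial quotients is $\hL\otimes_\Lambda C_\bullet(\wK,\wK')$.
\end{proof}

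\subsection{Absorbing sets}
Relative homology groups will be computed by the following observation.

\begin{lemma}
\label{lem:absorb}
Let $\phi_t$ be a semiflow, and let $P\subset P'$ be forward-invariant
sets, with $P$ open in $P'$. If every orbit starting in $P'$ meets $P$,
then $H_*(P',P)=0$.
\end{lemma}

\begin{proof}
The sets $P'\cap\phi_t^{-1}(P)$ form an increasing open cover of $P'$.
So for large $t$, the map $\phi_t$ sends any given relative cycle into
$P$. It is homotopic to the identity of the pair.
\end{proof}

In this situation, we say that $P$ \emph{absorbs} $P'$.

\section{Logarithmic forms and vanishing homology}
\label{sect:vanishing}

We now return to $X=\oX\setminus D$. We attach to each component of the
zero locus of a logarithmic form a rational subspace of $H^1(X,\R)$ and
a pair of spaces, and we study how these vary with the form.

\subsection{Logarithmic forms}
Put $\Omega=H^0(\oX,\Omega^1_{\oX}(\log D))$. By Hodge theory
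(\cite{D2}, \cite[Ch.~4]{PSt}), the forms in $\Omega$ are closed, and
\[
H^1(X,\C)=\Omega\oplus\overline{H^0(\oX,\Omega^1_{\oX})},\qquad
\Omega=F^1H^1(X,\C).
\]
If a real class decomposes as $\chi=\omega+\bar\eta$, put
$\omega_\chi=\omega+\eta$. Then $\re\omega_\chi$ represents $\chi$, and
the residues of $\omega_\chi$ are purely imaginary. These two
properties determine $\omega_\chi$. Indeed, the difference of two such
forms has no residues and has exact real part, so it vanishes. The map
$\chi\mapsto\omega_\chi$ is $\R$-linear.

Let $\widehat X$ be the real oriented blow-up of $\oX$ along $D$. It is
a compact manifold with corners, with interior $X$. Since the residues
are imaginary, $\re\omega_\chi$ extends to a smooth closed form on
$\widehat X$.

Let $\cT=T_{\oX}(-\log D)$. A smooth section of $\cT$ defines a real
vector field on $\oX$, whose flow preserves $X$ and every stratum of
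$D$. For $0\ne\omega\in\Omega$, let $Z(\omega)\subset\oX$ be the zero
locus of $\omega$ \emph{as a section of} $\cT^*$. It is a compact
analytic set, disjoint from the poles of $\omega$. Away from the poles,
it consists of the points where the restriction of $\omega$ to the
stratum through that point vanishes. A \emph{component} will always
mean a connected component. Critical points of holomorphic functions
are understood in the same logarithmic sense.

\subsection{The subspace attached to a component}
Let $Z\subset\oX$ be a connected compact analytic set. Define
\begin{align*}
E(Z)&=\{\chi\in H^1(X,\R)\mid \chi|_{U\cap X}=0
\text{ for some neighborhood $U$ of $Z$}\},\\
\Omega(Z)&=\{\omega\in\Omega\mid \omega=df\text{ near $Z$, with $f$
holomorphic and }f|_Z=0\}.
\end{align*}
By finite-dimensionality, one neighborhood works for all elements of
these spaces. Thus $E(Z)$ is the kernel of a restriction map, and so
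it is defined over $\Q$. Clearly $\Omega(Z)$ is a complex subspace of
$\Omega$.

\begin{lemma}
\label{lem:E}
\leavevmode
\begin{enumerate}
\item If $Z$ is a component of $Z(\omega)$, then $\omega\in\Omega(Z)$.
\item We have $\chi\in E(Z)$ if and only if $\omega_\chi\in\Omega(Z)$.
\item The space $E(Z)$ is a mixed Hodge substructure of $H^1(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\omega$ is holomorphic near $Z$, and its local primitives are
locally constant on $Z$. Normalized to vanish on $Z$, these primitives
glue on a neighborhood of $Z$, and so $\omega\in\Omega(Z)$.

(1) A dense open subset of each irreducible component of $Z$ is smooth
and lies in a single stratum. The form $\omega$ restricts to zero
there, so the preceding remark applies.

(2) If $\omega_\chi\in\Omega(Z)$, then clearly $\chi\in E(Z)$.
Conversely, let $\chi\in E(Z)$. The residues of $\omega_\chi$ along the
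components of $D$ that meet $Z$ vanish. Hence $\omega_\chi$ is
holomorphic near $Z$, and $\re\omega_\chi=du$ there, with $u$
pluriharmonic. By the maximum principle, $u$ is constant on $Z$. By the
open mapping theorem, the local primitives of $\omega_\chi$ are locally
constant on $Z$.

(3) By (2), the weight one part $E(Z)\cap H^1(\oX,\R)$ corresponds to
the complex subspace $\Omega(Z)\cap H^0(\Omega^1_{\oX})$. So it is a
Hodge substructure. For $\chi\in E(Z)$, the class of $\omega_\chi$ lies
in $F^1\cap E(Z)_\C$, and has the same residues as $\chi$. So the
induced Hodge filtration on the weight two quotient has type $(1,1)$.
\end{proof}

By (3), $E(Z)$ is pulled back from a quotient of the Albanese torus if
$X$ is compact, and from a quotient of the semi-abelian Albanese
variety if $X$ is quasi-projective; see \cite[\S10]{D3}.

\subsection{Tubes}
A \emph{tube} is a triple $(U,f,Q)$, where $U\subset\oX$ is open, $f$
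is holomorphic near $\overline U$, and $Q\subset\C$ is an open disk or
an open square, subject to two conditions:
\begin{itemize}
\item Near $\partial U\cap f^{-1}(\overline Q)$, we have
$U=\{r<\epsilon\}$ for a smooth function $r$, and
$(dr,df)\colon\cT\to\R\oplus\C$ is onto.
\item No critical value of $f|_{\overline U}$ lies on $\partial Q$.
\end{itemize}
The critical set of $f$ in $U\cap f^{-1}(Q)$ is compact and analytic,
so it has finitely many components. For a regular value $w\in Q$, put
\[
N=X\cap U\cap f^{-1}(Q),\qquad M=X\cap U\cap f^{-1}(w).
\]
Over the regular values, vector fields on $Q$ lift to sections of $\cT$
tangent to $\partial U$. Thus Ehresmann's argument shows that
$f\colon N\to Q$ is a locally trivial fibration over the regular
values. In particular, the homotopy type of $(N,M)$ does not depend on
$w$. It is that of a finite simplicial pair, since the closures of $N$
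and $M$ in $\widehat X$ are a compact manifold with corners and a neat
submanifold.

Let $Z$ be a component of $Z(\omega)$. A \emph{Milnor tube} for $Z$ is
a tube such that $df=\omega$, $f|_Z=0$, the set $Q$ is centered at $0$,
and $Z$ is the whole critical set of $f$ in $\overline U$.

Milnor tubes exist inside any neighborhood of $Z$. To see this, choose
a Hermitian metric on $\cT$, put $r=|\omega|^2$, and let $U$ be the
part of $\{r<\epsilon\}$ near $Z$. The set $f^{-1}(0)\setminus Z$ meets
each stratum in a manifold. By Sard's theorem, there are arbitrarily
small $\epsilon>0$ that are regular values of $r$ on all these
manifolds. Then $(dr,df)$ is onto along $\partial U\cap f^{-1}(0)$,
and every sufficiently small $Q$ will do.

\begin{definition}
For a right $\Z\pi$-module $L$, put $V_i(\omega,Z;L)=H_i(N,M;L)$, where
$(N,M)$ comes from a Milnor tube for $Z$.
\end{definition}

The next lemma is the usual additivity of vanishing cycles.

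\begin{lemma}
\label{lem:add}
Up to isomorphism, $V_i(\omega,Z;L)$ does not depend on the Milnor
tube. For any tube $(U,f,Q)$ with $df=\omega$,
\[
H_i(N,M;L)\cong\bigoplus_Z V_i(\omega,Z;L),
\]
where $Z$ runs through the components of $Z(\omega)$ in
$U\cap f^{-1}(Q)$.
\end{lemma}

\begin{proof}
For each such $Z$, choose the open set $U_Z$ of a Milnor tube, so that
the closures $\overline{U}_Z$ are disjoint and lie in $U$. Choose
disjoint disks $Q_c$ around the critical values $c$, small enough for
all these tubes, and join them to $w$ by disjoint arcs. The set $Q$
deformation retracts onto the union of the disks and arcs, and the
retraction lifts to $N$. By excision, $H_i(N,M;L)$ is the sum over $c$
of the homology of $N|_{Q_c}$ relative to a regular fiber.

Over $Q_c$, remove the sets $U_Z$ with $f(Z)=c$. On what remains, $f$
is a trivial fibration, by Ehresmann's argument. A second excision
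gives the formula, with the summands computed from the chosen tubes.
Finally, two Milnor tubes for the same $Z$ both contain a third one,
and the formula identifies the homology of each with that of the third.
\end{proof}

\subsection{Deforming the form}
Vanishing homology is conserved under those deformations which remain
exact near the component.

\begin{lemma}
\label{lem:conserve}
Let $Z$ be a component of $Z(\omega)$, and let $U$ be the open set of a
sufficiently small Milnor tube for $Z$. For all $\omega'\in\Omega(Z)$
sufficiently close to $\omega$, and all $L$,
\[
V_i(\omega,Z;L)\cong\bigoplus_{Z'\subset U}V_i(\omega',Z';L),
\]
where $Z'$ runs through the components of $Z(\omega')$ in $U$.
Moreover, $E(Z)\subset E(Z')$ for each $Z'$.
\end{lemma}

\begin{proof}
Take $U$ so small that every form in $\Omega(Z)$ has a primitive near
$\overline U$ vanishing on $Z$, and every class in $E(Z)$ vanishes on
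$U\cap X$. The last assertion is then clear.

Let $(U,f,Q)$ be the Milnor tube, with $Q$ a disk, and let $f'$ be the
primitive of $\omega'$. The functions $f_t=(1-t)f+tf'$, $0\le t\le1$,
are $C^1$-close to $f$ on $\overline U$. Their critical points in
$\overline U$ are therefore close to $Z$, and their critical values are
close to $0$. So each $(U,f_t,Q)$ is a tube, and a fixed $w\ne0$ is a
regular value of every $f_t$. Lift $\partial/\partial t$ to a
logarithmic vector field which is tangent to $\partial U$ and preserves
$f_t$ near $f_t^{-1}(\partial Q\cup\{w\})$. Its flow is an isotopy in
$X$ between the pairs $(N,M)$ for $f$ and for $f'$. Now apply Lemma
\ref{lem:add} to $f'$.
\end{proof}

\begin{lemma}
\label{lem:strat}
There is a finite partition of $\Omega\setminus\{0\}$ into connected,
Zariski locally closed sets, over each of which the family of triples
$(\oX,D,Z(\omega))$ is locally topologically trivial. Along each of
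these sets, the subspaces $E(Z)$ attached to the components are locally
constant. In particular, the set
\[
\EE=\{E(Z)\mid Z\text{ is a component of }Z(\omega),\
0\ne\omega\in\Omega\}
\]
is finite.
\end{lemma}

\begin{proof}
Consider the projection
$\oX\times\mathbb P(\Omega)\to\mathbb P(\Omega)$, a holomorphic map of
compact manifolds. It admits a Whitney stratification compatible with
$D\times\mathbb P(\Omega)$ and with the universal zero locus, and by
Thom's first isotopy lemma it is locally trivial over each stratum of
the target \cite[Part I, \S\S1.5--1.7]{GM}. These strata are finite in
number, and algebraic by Chow's theorem. Take their preimages in
$\Omega\setminus\{0\}$.

A local trivialization gives isotopies of $(\oX,D)$ that carry one zero
locus to another. They act trivially on $H^1(X,\R)$, and so they
preserve the subspaces $E(Z)$.
\end{proof}

\section{The localization formula}
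\label{sect:local}

Fix $\chi\ne0$ and write $\omega=\omega_\chi$. This section is devoted
to the following result.

\begin{theorem}
\label{thm:local}
Let $(N,M)$ be the disjoint union of the pairs given by small Milnor
tubes for the components of $Z(\omega)$. Let $(\wN,\wM)$ be its
preimage in $\wX$. Then there is a chain homotopy equivalence of finite
free $\hL$-complexes
\[
\hL\otimes_\Lambda C_\bullet(\wN,\wM)\simeq
\hL\otimes_\Lambda C_\bullet(\wX).
\]
\end{theorem}

Here $C_\bullet$ denotes the equivariant chains of a finite model.
Tensoring with a right $\hL$-module gives Theorem \ref{thm:A}. In the
proof we are free to choose the tubes, since the argument of Lemma
\ref{lem:add} applies equally well to chain complexes.

\subsection{A flow of constant argument}
Consider the integrals of $\omega$ along paths that avoid the poles and
have both endpoints in $Z(\omega)$. By Lemma \ref{lem:E}(1), such an
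integral depends only on the class of the path in homology relative to
$Z(\omega)$. So these \emph{periods} form a countable set. Choose
$\theta\in(-\pi/4,\pi/4)$ which is not the argument of a non-zero
period.

Choose disjoint connected neighborhoods of the components, on which
$\omega$ has a primitive $f$ vanishing on $Z(\omega)$. Write
$e^{-i\theta}f=x+iy$. Inside these neighborhoods, choose Milnor tubes
with the common square
\[
Q=\{|x|<\delta,\ |y|<\delta\},
\]
and let $N$ be the union of the corresponding sets. Put
\[
N^+=N\cap\{x>\delta/2\},\qquad M=N\cap\{x=3\delta/4,\ y=0\}.
\]
As $f$ is a fibration away from $0$, the inclusion $M\subset N^+$ is a
homotopy equivalence.

Let $\psi=|\omega|^2$. The Hermitian metric gives a smooth section $v$
of $\cT$ with
\begin{equation}
\label{eq:v}
\omega(v)=\psi\,e^{i\theta}.
\end{equation}
After adding a section of $\ker\omega$, we may assume $dr(v)=0$ near
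$\partial U\cap f^{-1}(\overline Q)$, for each of the tubes. Let
$\phi_t$ denote the flow of $v$ on $X$, as well as its lift to $\wX$.
It is complete, because $\oX$ is compact. In $N$, the function $y$ is
constant along orbits, and $x$ is non-decreasing. Hence an orbit can
enter $N$ only through $x=-\delta$, and can leave only through
$x=\delta$.

Let $h\colon\wX\to\R$ be a primitive of $\re\omega$. Then
$h(gp)=h(p)+\chi(g)$, and $h$ has derivative $\psi\cos\theta\ge0$ along
orbits. On $\wN$, the function $c=h-\re f$ is locally constant. We call
it the \emph{level}. Put
$\kappa=2\delta(\cos\theta-|\sin\theta|)>0$.

\begin{lemma}
\label{lem:flow}
The flow on $\wX$ has the following properties.
\begin{enumerate}
\item If $h$ is bounded on a forward orbit, then the orbit eventually
stays in one component of $\wN$. Moreover, $f$ tends to $0$ along it,
and $h$ tends to the level of that component.
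\item If an orbit leaves $\wN$ at level $c$, and later enters $\wN$ at
level $c'$, then $c'\ge c+\kappa$.
\item Along every forward orbit starting in $\wM$, we have
$h\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along the orbit, $\psi$ is integrable. It is also uniformly
continuous in $t$, by compactness of $\oX$. So $\psi\to0$, and the
projected orbit approaches $Z(\omega)$.

(2) Suppose the orbit leaves at $(x,y)=(\delta,y_1)$ and enters at
$(-\delta,y_2)$. By \eqref{eq:v}, the integral of $\omega$ along this
segment is $\tau e^{i\theta}$, with $\tau\ge0$. Therefore
\[
c'-c=(\tau+2\delta)\cos\theta-(y_1-y_2)\sin\theta\ge\kappa .
\]

(3) Suppose $h$ is bounded on the orbit of $m\in\wM$. Project to $X$,
and take $t$ large. By (1), we can join both $m$ and $\phi_t(m)$ to
$Z(\omega)$ inside the chosen neighborhoods. The resulting period is
\[
f(m)+e^{i\theta}\int_0^t\psi(\phi_s m)\,ds-f(\phi_t m).
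\]
It is independent of $t$, for large $t$. Letting $t\to\infty$, we find
that it equals $(3\delta/4+\int_0^\infty\psi)\,e^{i\theta}$. This
contradicts the choice of $\theta$.
\end{proof}

\subsection{Thimbles}
Write $\wN_{>a}$ for the part of $\wN$ of level greater than $a$.
Filter $\wX$ by the open, forward-invariant sets
\[
A_a=\{h>a\}\cup\bigcup_{t\ge0}\phi_t(\wN_{>a}).
\]
We have $\{h>a\}\subset A_a\subset\{h>a-2\delta\}$, so this filtration
is at bounded distance from the filtration by $h$.

Next, attach a ray to each point of $\wM$:
\[
\Theta^+=\wM\times[0,\infty),\qquad
\Theta=\wN\cup_{\wM\times\{0\}}\Theta^+ .
\]
Define an equivariant map $u\colon\Theta\to\wX$ by the inclusion on
$\wN$, and by $u(m,t)=\phi_t(m)$ on $\Theta^+$. The level extends to a
locally constant function on $\Theta$. Let $\Theta_a$ consist of all
points of level greater than $a$, together with the points
$(m,t)\in\Theta^+$ such that $h(\phi_t m)>a$. Then $\Theta$ is a
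filtered space, and $u(\Theta_a)\subset A_a$.

Apply Lemmas \ref{lem:flow}(3) and \ref{lem:absorb} to the translation
semiflow on $\Theta^+$. We obtain
\begin{equation}
\label{eq:rays}
H_*(\Theta^+,\Theta^+\cap\Theta_b)=0\quad\text{for all $b$},
\end{equation}
and the same holds on each level separately.

\begin{prop}
\label{prop:window}
If $0<b-a\le\kappa$, then
$u_*\colon H_*(\Theta_a,\Theta_b)\to H_*(A_a,A_b)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $B$, $B^+$, $M_B$, $\Theta_B$ and $\Theta_B^+$ be the parts of
$\wN$, $\wN^+$, $\wM$, $\Theta$ and $\Theta^+$ whose level lies in
$(a,b]$. Levels greater than $b$ contribute nothing to
$H_*(\Theta_a,\Theta_b)$. By \eqref{eq:rays}, neither do levels at most
$a$. Using \eqref{eq:rays} once more, we get isomorphisms induced by
inclusions,
\begin{equation}
\label{eq:source}
\begin{split}
H_*(B,M_B)\to H_*(\Theta_B,\Theta_B^+)
&\leftarrow H_*(\Theta_B,\Theta_B\cap\Theta_b)\\
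&\to H_*(\Theta_a,\Theta_b).
\end{split}
\end{equation}

Let $O$ and $P$ be the forward orbits of $B$ and $B^+$. Both are open.
We make four observations.

(i) \emph{We have $O=B\cup P$ and $B\cap P=B^+$.} An orbit can leave
$B$ only after passing through $B^+$. By Lemma \ref{lem:flow}(2), it
never returns to $B$.

(ii) \emph{The set $P\cap A_b$ absorbs $P$.} An orbit starting in $B^+$
must leave $B$, by Lemma \ref{lem:flow}(1). After that, either
$h\to\infty$, or the orbit enters $\wN$ again, at a level greater than
$a+\kappa\ge b$.

(iii) \emph{The set $P\cap A_b$ absorbs $O\cap A_b$.} Consider a point
of $O$ whose forward orbit misses $P$. This orbit stays in $B$, so $h$
increases along it to a level at most $b$. By Lemma \ref{lem:flow}(2),
the point does not lie on the forward orbit of $\wN_{>b}$. Hence it is
not in $A_b$.

(iv) \emph{The set $O\cup A_b$ absorbs $A_a$.} Consider an orbit
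starting in $A_a$ on which $h$ is bounded. It ends in a component of
$\wN$, and by Lemma \ref{lem:flow}(1) and (2) the level of this
component is greater than $a$. So the component lies in $B$ or in
$A_b$. Every other orbit meets $A_b$.

By excision and Lemma \ref{lem:absorb}, these observations give
isomorphisms induced by inclusions,
\begin{equation}
\label{eq:target}
\begin{split}
H_*(B,B^+)\to H_*(O,P)&\leftarrow H_*(O,P\cap A_b)\\
&\to H_*(O,O\cap A_b)\to H_*(A_a,A_b).
\end{split}
\end{equation}
The map $u$ sends $(\Theta_B,\Theta_B^+)$ to $(O,P)$, and it sends
$\Theta_B\cap\Theta_b$ into $P\cap A_b$. So it maps \eqref{eq:source}
to \eqref{eq:target}. On the first terms it is an isomorphism, because
$M\subset N^+$ is a homotopy equivalence. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Filter $\wN$ by its level, and consider the $\hL$-linear chain maps
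\[
\hS(\wN,\wM)\longrightarrow\hS(\Theta,\Theta^+)\longleftarrow
\hS(\Theta)\xrightarrow{\ u\ }\hS(\wX).
\]
The first is a quasi-isomorphism, since $(\Theta,\Theta^+)$ deformation
retracts onto $(\wN,\wM)$ on each level. The second is one by
\eqref{eq:rays}. The third is one by Proposition \ref{prop:window} and
Lemma \ref{lem:window}.

A homotopy equivalence between $(N,M)$ and a finite simplicial pair
lifts to the covers and respects levels. So by Lemma
\ref{lem:cellular}, the left end is quasi-isomorphic to
$\hL\otimes_\Lambda C_\bullet(\wN,\wM)$.

At the right end, we may filter by $h$. This function extends
continuously to the universal cover of $\widehat X$. An open subset of
a manifold with corners has the same homology as its interior. So we
may replace $X$ by the compact polyhedron $\widehat X$, and Lemma
\ref{lem:cellular} identifies the right end with
$\hL\otimes_\Lambda C_\bullet(\wX)$.

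Finally, quasi-isomorphic bounded complexes of free modules are chain
homotopy equivalent.\qed

\section{The Bieri--Neumann--Strebel--Renz invariants}
\label{sect:sigma}

We first read off a local criterion from the localization formula. We
then deform the form, so as to pass from one class outside $\Sigma^q$
to a whole subspace of such classes.

\subsection{A local criterion}

\begin{prop}
\label{prop:criterion}
Let $\chi\ne0$ and $i\ge0$. Then $H_i(X;\widehat{R\pi}_\chi)=0$ if and
only if $V_i(\omega_\chi,Z;R\pi)=0$ for every component $Z$ of
$Z(\omega_\chi)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:A} to $L=\widehat{R\pi}_\chi$. The class $\chi$
vanishes on each Milnor tube, so Lemma \ref{lem:induced} applies.
\end{proof}

The coefficient module in this criterion no longer depends on $\chi$.
Moreover, the criterion makes sense for all forms in $\Omega$, whatever
their residues. Both facts are used in the next proof.

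\subsection{Proof of Theorem \ref{thm:B}}
Let $\EE$ be the finite set from Lemma \ref{lem:strat}. By Lemma
\ref{lem:E}(3), its members are mixed Hodge substructures.

Let $\chi\ne0$ lie outside $\Sigma^q(X;R)$. By Proposition
\ref{prop:criterion}, there are an integer $i\le q$ and a component $Z$
of $Z(\omega_\chi)$ with $V_i(\omega_\chi,Z;R\pi)\ne0$. Put $E=E(Z)$.
Then $E\in\EE$, and $\chi\in E$ by Lemma \ref{lem:E}. It suffices to
prove that $E$ is disjoint from $\Sigma^q(X;R)$.

Let $\Omega_E\subset\Omega$ be the complex span of the forms
$\omega_{\xi}$, $\xi\in E$. By Lemma \ref{lem:E}(2),
\begin{equation}
\label{eq:span}
E\subset E(Z')\quad\text{implies}\quad\Omega_E\subset\Omega(Z').
\end{equation}
One of the sets in the partition of Lemma \ref{lem:strat} meets
$\Omega_E$ in a dense Zariski open subset $W$, which is connected. The
pairs $(\omega',Z')$, with $\omega'\in W$ and $Z'$ a component of
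$Z(\omega')$, form a finite covering space of $W$. Call such a pair
\emph{active} if
\[
E\subset E(Z')\qquad\text{and}\qquad V_i(\omega',Z';R\pi)\ne0 .
\]

Active pairs exist. Indeed, $W$ contains forms arbitrarily close to
$\omega_\chi$, and these lie in $\Omega(Z)$ by \eqref{eq:span}. By
Lemma \ref{lem:conserve}, one of the components into which $Z$ splits
is active.

Being active is a locally constant condition on the covering space.
For the first condition, this is Lemma \ref{lem:strat}. Suppose the
first condition holds at $(\omega',Z')$. By \eqref{eq:span}, Lemma
\ref{lem:conserve} applies to all nearby forms in $W$. By local
triviality, each of them has exactly one component near $Z'$. So the
vanishing homology is locally constant, up to isomorphism.

Since $W$ is connected, every $\omega'\in W$ belongs to an active pair.
By Proposition \ref{prop:criterion}, we conclude that
$\xi\notin\Sigma^q(X;R)$ whenever $\xi\in E$ and $\omega_\xi\in W$.

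The forms $\omega_\xi$, $\xi\in E$, make up a real subspace that spans
$\Omega_E$ over $\C$. A non-zero complex polynomial on $\Omega_E$
cannot vanish identically on such a subspace. Hence the classes $\xi$
with $\omega_\xi\in W$ are dense in $E$. As $\Sigma^q(X;R)$ is open
(Lemma \ref{lem:open}), it is disjoint from $E$.\qed

\subsection{Finiteness properties}
Let $G$ be a group of type $\mathrm{FP}_q$, and let $K$ be a subgroup
containing $[G,G]$. Bieri and Renz \cite{BR} proved that $K$ is of type
$\mathrm{FP}_q$ if and only if every non-zero homomorphism
$G/K\to\R$ lies in $\Sigma^q(G;\Z)$. This gives the following.

\begin{corollary}
\label{cor:FP}
Let $\pi$ be the fundamental group of an aspherical quasi-K\"ahler
manifold, and let $q\ge1$. There are rational subspaces
$E_1,\dots,E_m$ of $H^1(\pi,\R)$ such that a subgroup
$K\supset[\pi,\pi]$ is of type $\mathrm{FP}_q$ if and only if
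\[
H^1(\pi/K,\R)\cap E_j=0\quad\text{for all $j$}.
\]
In particular, for each $k$, the epimorphisms $\pi\to\Z^k$ with kernel
of type $\mathrm{FP}_q$ form a Zariski open subset of the set of all
epimorphisms. If $\Sigma^q(\pi;\Z)$ is non-empty, then a generic
epimorphism $\pi\to\Z$ has kernel of type $\mathrm{FP}_q$.
\end{corollary}

This applies, for instance, to pure braid groups, to the groups of all
$K(\pi,1)$ arrangements, and to torsion-free lattices in
$\mathrm{PU}(n,1)$.

\begin{example}
\label{ex:bott}
Let $X$ be compact. Suppose each component $Z$ of $Z(\omega_\chi)$ is
smooth, and the Hessian of the primitive is non-degenerate in the
normal directions. Let $d$ be the complex codimension of $Z$. Then
$\re f$ is a Morse--Bott function of index $d$ along $Z$, and the Thom
isomorphism gives
\[
V_i(\omega_\chi,Z;\Z\pi)\cong H_{i-d}(Z;\Z\pi\otimes o),
\]
where $o$ is an orientation character. This group is zero for $i<d$,
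and it surjects onto $\Z/2$ for $i=d$. Thus $\chi\in\Sigma^q(X;\Z)$ if
and only if every component has codimension greater than $q$.
\end{example}

\section{Jump loci and twisted Betti numbers}
\label{sect:jump}

In this last section, we apply the localization formula to
finite-dimensional coefficients. The link with Novikov rings is
provided by valuations.

\subsection{Characters over a valued field}
Let $\k\subset K$ be fields, and let
$\operatorname{val}\colon K^\times\to\R$ be a non-archimedean valuation
which is trivial on $\k$. Let $L$ be a finite-dimensional right
$\k\pi$-module.

\begin{prop}
\label{prop:valued}
Let $\rho\colon\pi\to K^\times$ be a character such that
$\chi=\operatorname{val}\circ\rho$ is non-zero. Then
\[
\dim_K H_q(X;L\otimes\rho)=
\sum_Z\dim_K V_q(\omega_\chi,Z;L\otimes\rho).
\]
\end{prop}

\begin{proof}
Both sides are unchanged if we complete $K$. The entries of the matrix
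by which $g\in\pi$ acts on $L\otimes\rho$ have valuation at least
$\chi(g)$. So the action extends to $\widehat{\Z\pi}_\chi$, and Theorem
\ref{thm:A} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
For a rational subspace $E$, let $\TT_E$ be the subtorus generated by
the characters $g\mapsto t^{\nu(g)}$, with $t\in\k^\times$ and
$\nu\in E\cap H^1(X,\Z)$.

Let $Y$ be an irreducible component of $\VV^q_s(X,L)$, of dimension
$d>0$. Let $K=\k(Y)$, and let $\rho\colon\pi\to K^\times$ be the
tautological character. Its values generate $K$ over $\k$. So there are
$g_1,\dots,g_d\in\pi$ whose images form a transcendence basis. Give
these images $\Q$-linearly independent real values, and extend the
resulting monomial valuation to $K$. Then
$\chi=\operatorname{val}\circ\rho$ has image of rank at least $d$.

Put $E=\bigcap_Z E(Z)$, where $Z$ runs through the components of
$Z(\omega_\chi)$. There is at least one component, by Proposition
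\ref{prop:valued}. The subspace $E$ is rational and contains $\chi$.
Hence $\dim E\ge d$.

Let $\sigma\in\TT_E$. Since $\sigma$ takes values in $\k^\times$, we
have $\operatorname{val}\circ(\sigma\rho)=\chi$. By the definition of
$E$, the local system $\sigma$ is trivial on small Milnor tubes for
$\omega_\chi$. So Proposition \ref{prop:valued} gives
\[
\dim_K H_q(X;L\otimes\sigma\rho)=\dim_K H_q(X;L\otimes\rho)\ge s .
\]
As $\sigma\rho$ is the generic point of $\sigma Y$, it follows that
$\sigma Y\subset\VV^q_s(X,L)$.

Thus $\TT_E\cdot Y$ is an irreducible subset of $\VV^q_s(X,L)$
containing the component $Y$, and so it equals $Y$. Since
$\dim\TT_E\ge d$, the variety $Y$ is a single coset of $\TT_E$.

Finally, suppose $\k$ has characteristic $p>0$. The locus
$\VV^q_s(X,\k)$ is defined over $\F_p$. So each of its components,
including the isolated points, contains a character with values in
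$\overline{\F}_p^{\times}$. Such a character has finite order.\qed

\subsection{Congruence covers}
Let $X_n\to X$ be the cover with deck group $H_1(X,\Z/n)$. A function
of $n$ is \emph{polynomial periodic} if it is a polynomial in $n$ whose
coefficients are periodic functions of $n$. Sarnak and Adams \cite{SA}
showed that the rational Betti numbers of $X_n$ have this property.
Theorem \ref{thm:C} gives a modular counterpart.

\begin{corollary}
\label{cor:periodic}
For every prime $p$ and every $q$, the function
$n\mapsto\dim H_q(X_n;\F_p)$ is polynomial periodic on the integers
prime to $p$.
\end{corollary}

\begin{proof}
Let $\k=\overline{\F}_p$. The homology of $X_n$ splits according to the
characters of the deck group, so
\[
\dim H_q(X_n;\F_p)=
\sum_{s\ge1}\#\{\rho\in\VV^q_s(X,\k)\mid\rho^n=1\}.
\]
An intersection of torsion cosets is a finite disjoint union of torsion
cosets. By inclusion--exclusion, it is enough to count the $n$-torsion
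points on one coset $\tau T$ of a subtorus $T$. There are $n^{\dim T}$
of them if $\tau^n\in T$, and none otherwise.
\end{proof}

\subsection{Bounds on twisted Betti numbers}
Let $\k$ be any field, and let $\nu\colon\pi\to\Z$ be an epimorphism.
The equivariant spectral sequence \cite[\S9]{PS1} bounds the rank of
the $\k[t^{\pm1}]$-module $H_q(X;\k\Z_\nu)$ by the Aomoto--Betti number
\[
\beta_q(X,\nu_\k)=\dim_\k H^q(H^*(X,\k),\cdot\nu_\k).
\]
For quasi-K\"ahler manifolds, we can compute this rank exactly.

\begin{corollary}
\label{cor:bounds}
With notation as above,
\[
\rank H_q(X;\k\Z_\nu)=\sum_Z\dim_\k V_q(\omega_\nu,Z;\k)
\le\beta_q(X,\nu_\k).
\]
Moreover, for every $\chi\ne0$ and every finite-dimensional right
$\k\pi$-module $L$,
\[
\sum_Z\dim_\k V_q(\omega_\chi,Z;L)\le\dim_\k H_q(X;L).
\]
\end{corollary}

\begin{proof}
Let $K$ be the fraction field of $\k[\chi(\pi)]$, with its monomial
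valuation, and let $\rho$ be the tautological character. It is trivial
on the Milnor tubes. So by Proposition \ref{prop:valued},
\[
\dim_K H_q(X;L\otimes\rho)=\sum_Z\dim_\k V_q(\omega_\chi,Z;L).
\]
For $\chi=\nu$ and $L=\k$, this is the asserted equality. In general,
specialize $\rho$ to the trivial character, and use semicontinuity.
\end{proof}

We close with an example in which Theorem \ref{thm:C} rules out a
homotopy type that the complex jump loci allow.

\begin{example}
\label{ex:ledrappier}
Fix $q\ge2$ and a prime $p$, and write
$\Z[\pi_1(T^2)]=\Z[s^{\pm1},t^{\pm1}]$. Form a complex $Y$ from
$T^2\vee S^q$ by attaching two cells of dimension $q+1$, along
$p\cdot[S^q]$ and $(1+s+t)\cdot[S^q]$. Over $\C$, every non-empty jump
locus of $Y$ is either $\{1\}$ or the whole character torus. In
characteristic $p$, however, the curve $1+s+t=0$ is a component of
$\VV^q_1(Y,\overline{\F}_p)$, and it is not a translated subtorus.
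Hence no quasi-K\"ahler manifold is homotopy equivalent to a complex
with $(q+1)$-skeleton $Y$.
\end{example}

\end{document}
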